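\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
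\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Large-$N$ factorization for lattice Yang--Mills at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove large-$N$ factorization of Wilson loop expectations for $\U(N)$ and $\SU(N)$ lattice Yang--Mills theory with the Wilson action, at \emph{every} positive 't~Hooft coupling and in every dimension $d\geq 3$. On a large torus, each Wilson loop observable is asymptotically equal to its average over translations. As a consequence, the pure phases of the periodic infinite volume states factorize with probability tending to one, and their limit points are translation invariant solutions of the closed master loop equation. In infinite volume, factorization was previously known only at strong coupling.

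The proof uses no expansion. We establish an \emph{infrared bound} of order $N^{-2}$ for the moments of the electric field, and we show, through the spectral curve of a single plaquette, that these moments determine all Wilson loops.
\end{abstract}

\tableofcontents

\section{Introduction}

The large-$N$ approach to Yang--Mills theory, initiated by 't~Hooft \cite{tH}, rests on one hypothesis: as the size $N$ of the matrices grows, the normalized traces $W_\ell$ of holonomies stop fluctuating. If this is so, the theory is described by a deterministic function on loops, the \emph{master field} \cite{Wit}, and the Schwinger--Dyson equations close into the nonlinear equation of Makeenko and Migdal \cite{MM}.

\begin{defn}\label{def:fact}
A sequence $\nu_N$ of probability measures on configurations of $N\times N$ matrices \textbf{factorizes} if, for all loops $\ell_1,\dots,\ell_n$,
\[
\lim_{N\to\infty}\Big(\EE_{\nu_N}[W_{\ell_1}\cdots W_{\ell_n}]-\EE_{\nu_N}[W_{\ell_1}]\cdots\EE_{\nu_N}[W_{\ell_n}]\Big)=0.
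\]
Equivalently, $\Var_{\nu_N}(W_\ell)\to0$ for every loop $\ell$.
\end{defn}

In two dimensions the theory is exactly solvable and its large-$N$ limit is well understood \cite{GW,Lev,BG,BCS2}. In dimension $d\geq3$, factorization was first proved by Chatterjee \cite{Cha} for $\mathrm{SO}(N)$ and then by Jafarov \cite{Jaf} for $\SU(N)$. Borga, Cao and Shogren-Knaak \cite{BCS} treated $\U(N)$ and expressed the limit as a sum over planar surfaces. Shen, Zhu and Zhu \cite{SZZ} and Nissim \cite{Nis} obtained explicit ranges of couplings using Langevin dynamics, and Lemoine \cite{Lem} treated the heat-kernel action. All these results require the inverse coupling $\beta$ to be small, since they rely on a contraction estimate, a convergent expansion or a curvature bound. The continuum limit lies at the opposite end, $\beta\to\infty$. The first open problem in \cite[Section 3.3]{BCS} asks what the large-$N$ limit is beyond strong coupling.

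The goal of this paper is to prove factorization for all $\beta>0$. Some care is needed in the formulation. First-order bulk transitions are expected for $d\geq4$ \cite{Cre}, and a mixture of two phases does not factorize. The statement to aim for is therefore that the choice of a global phase is the only randomness which survives as $N\to\infty$.

\begin{rmk}[\textsc{factorization is not a formal consequence of the loop equations}]
Integration by parts shows that every large-$N$ limit is a \emph{random} solution of the Makeenko--Migdal equation. This does not prevent the solution from fluctuating from place to place inside a single pure phase, and for other actions this does happen. Take the action $\beta\sum_p|\Tr Q_p|^2$. The symmetry $Q_e\mapsto-Q_e$ of a single edge forces $\EE[W_p]=0$ in every Gibbs measure, while $|W_p|$ is typically close to $1$ when $\beta$ is large. A proof must therefore use the specific form of the Wilson action.
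\end{rmk}

\subsection{Lattice Yang--Mills theory}

Fix $d\geq3$ and $\beta>0$. A \textbf{configuration} $Q$ assigns a matrix $Q_e$ in $\U(N)$, or in $\SU(N)$, to each oriented edge $e$, with $Q_{e^{-1}}=Q_e^{-1}$. A \textbf{loop} is a closed path $\ell=e_1\cdots e_n$ in $\ZZ^d$, possibly with backtracks. We set
\[
Q_\ell:=Q_{e_1}\cdots Q_{e_n},\qquad W_\ell:=\tr Q_\ell,\qquad\text{where }\tr:=\tfrac1N\Tr .
\]
A \textbf{plaquette} is a loop around a unit square, and $\cP(e)$ denotes the set of the $2(d-1)$ plaquettes whose first edge is $e$.

For even $L$, the \textbf{lattice Yang--Mills measure} on the torus $\Lambda=(\ZZ/L\ZZ)^d$ is
\begin{equation}\label{eq:measure}
\mu_{N,L}(dQ):=Z^{-1}\exp\Big(\beta N\sum_p\Tr Q_p\Big)\prod_e dQ_e .
\end{equation}
Here each square appears once with each orientation and $dQ_e$ is Haar measure. This is the normalization of \cite{BCS}. We write $\EE$ and $\|\cdot\|_2$ for the expectation and the $L^2$ norm under $\mu_{N,L}$, and we extend configurations periodically to $\ZZ^d$.

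Every weak limit point of $\mu_{N,L}$ as $L\to\infty$ is a translation invariant Gibbs measure, which we call a \textbf{periodic state}. It decomposes uniquely into ergodic Gibbs measures \cite[Chapter 14]{Geo}, which we call its \textbf{pure phases}.

\subsection{Informal statement of the main result}

The precise version of the following result is contained in Theorems \ref{thm:torus}, \ref{thm:pure} and \ref{thm:limits}.

\begin{thm}[\textsc{factorization at every coupling -- informal statement}]
Let $d\geq3$ and $\beta>0$, and let the gauge group be $\U(N)$ or $\SU(N)$. Outside a set whose weight tends to zero, the pure phases of the periodic states factorize. Along subsequences their Wilson loop expectations converge,
\[
\EE[W_{\ell_1}\cdots W_{\ell_n}]\longrightarrow\prod_{i=1}^n\phi(\ell_i),
\]
where $\phi$ is a translation invariant solution of the limiting master loop equation.
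\end{thm}

This extends to all couplings the factorization formula of \cite[Theorem 3.4]{BCS} and the master loop equation satisfied by its limit. It includes four dimensions at arbitrarily weak coupling. We do not prove that $\phi$ is unique, and we do not obtain a rate of convergence.

The proof has three ingredients. Single out one coordinate as time.
\begin{enumerate}
\item The Wilson action couples two consecutive time layers by a Gaussian kernel restricted to the group. Wick calculus for this kernel shows that an observable living on the two layers differs from its mirror image by $O(1/N)$ (Section \ref{sec:wick}).
\item The master loop equation carries moments of the electric field from one side of a layer to the other. Together with the first ingredient and reflection positivity, this gives an infrared bound of order $N^{-2}$ for these moments, which is summable when $d\geq3$ (Sections \ref{sec:electric} and \ref{sec:IR}).
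\item The electric field sees $Q_p-Q_p^{-1}$ rather than $Q_p$, so it is not clear that its moments determine the Wilson loops. We prove that they do, at every coupling. This reduces to a statement about a single probability measure on the circle (Sections \ref{sec:separation} and \ref{sec:oneplaq}).
\end{enumerate}

We borrow several ideas. Infrared bounds go back to Fr\"ohlich, Simon and Spencer \cite{FSS}. The passage from short to long distances by reflection positivity is in the spirit of \cite{ADC}. The Wick product is classical \cite{Ber}, and the picture of $N\to\infty$ as a classical limit is developed in \cite{Yaf}. The matrix of generators in Section \ref{sec:limits} is that of Perelomov and Popov; see \cite{Bia}. The function $\Gamma$ of Section \ref{sec:oneplaq} is related to Matytsin's complex Burgers equation \cite{Mat}. Finally, selecting solutions of loop equations by positivity is the principle of the numerical bootstrap \cite{AK,KZ}.

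\section{Background}\label{sec:background}

Until Section \ref{sec:SUN}, all proofs are written for $\U(N)$.

\subsection{Trace polynomials}

Each configuration $Q$ on $\ZZ^d$, of any matrix size, defines a function $\tau_Q(\ell):=\tr Q_\ell$ on loops. Let $\cT$ be the closure of the set of all $\tau_Q$ under pointwise convergence. It is a compact metrizable space. We extend $\tau\in\cT$ linearly to combinations of loops with a common base point. For a plaquette $p$, the numbers $\tau(p^n)$, $n\in\ZZ$, are the moments of a probability measure $\rho_p$ on the unit circle. For every Laurent polynomial $f$ and every loop $\ell$ with the same base point as $p$,
\begin{equation}\label{eq:dom}
|\tau(f(p)\,\ell)|\leq\int|f|\,d\rho_p ,
\end{equation}
because this holds for unitary matrices and passes to the limit.

A \textbf{trace polynomial} is a polynomial in $N^{-2}$ and finitely many $W_\ell$, with complex coefficients independent of $N$. Setting $N^{-2}=0$ in a trace polynomial $F$ gives a continuous function $F^\infty$ on $\cT$, and $F=F^\infty(\tau_Q)+O(N^{-2})$ uniformly in $Q$. An identity between trace polynomials which holds for all $N$ passes to these functions, since $\tau_{Q\otimes I}=\tau_Q$. Constants $C$ and $O(\cdot)$ may depend on $\beta$, $d$ and the trace polynomials involved, but never on $N$ or $L$. We always assume that $L$ is large compared to the supports of these polynomials.

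Let $\eps_{ab}$ be the matrix units. We will repeatedly use the contraction rules
\begin{equation}\label{eq:contr}
\frac1N\sum_{a,b}\tr(A\eps_{ab}B\eps_{ba})=\tr A\,\tr B,\qquad
\frac1N\sum_{a,b}\tr(A\eps_{ab})\tr(B\eps_{ba})=\frac{\tr(AB)}{N^2}.
\end{equation}

Choose one of the $d$ coordinates and call it $t$. The subgraphs $\{t=c\}$, $c\in\ZZ$, are the \textbf{layers}, and $\{0\leq t\leq1\}$ is the \textbf{slab}. Lattice symmetries act on observables by moving their loops. We write $T_x$ for translation by $x$, $T$ for the unit translation in the $t$ direction, and $\theta_c$ for the reflection $t\mapsto2c-t$. For a complex function $h$ on the layer $\{t=0\}$ of the torus, with $\ell^2$ norm $\|h\|$, set
\[
F_h:=\sum_xh(x)\,T_xF .
\]

\begin{defn}
For trace polynomials $F,F'$ we write $F\approx F'$ if there is a constant $C$ such that $\|F_h-F'_h\|_2\leq C\|h\|/N$ for all $N$, all large $L$ and all $h$.
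\end{defn}

The relation $\approx$ is preserved by $T$ and by the reflections $\theta_c$. Its uniformity in $h$ is what will give control at long distances.

\subsection{Finite-$N$ master loop equation}

For a skew-Hermitian matrix $X$, let $\delta_{e,X}$ be the derivative along $Q_e\mapsto e^{sX}Q_e$, and extend it complex linearly in $X$. Thus $\delta_{e,X}Q_e=XQ_e$ and $\delta_{e,X}Q_e^{-1}=-Q_e^{-1}X$. We abbreviate $\delta_{e,ab}:=\delta_{e,\eps_{ab}}$. The logarithmic derivative of the density in \eqref{eq:measure} is $\beta N\Tr(XR_e)$, where
\[
R_e:=\sum_{p\in\cP(e)}(Q_p-Q_p^{-1}).
\]

A \textbf{marked} trace polynomial $\Phi(Y_1,\dots,Y_n)$, with marks at edges $e_1,\dots,e_n$, is defined like a trace polynomial, except that in each monomial every matrix $Y_j$ is inserted exactly once into a loop, at a visit to the initial vertex of $e_j$. For a single mark at $e$, set
\begin{equation}\label{eq:S}
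\sS\Phi:=\Phi(\beta R_e)+\frac1N\sum_{a,b}\delta_{e,ba}\Phi(\eps_{ab}).
\end{equation}
By \eqref{eq:contr}, this is a trace polynomial. The identity $\EE[\sS\Phi]=0$ is the finite-$N$ master loop equation; compare \cite[Theorem 2.7]{BCS}. We need its $L^2$ version.

\begin{lem}\label{lem:stein}
We have $\sS\Phi\approx0$.
\end{lem}

\begin{proof}
Write $\Phi(Y)=\tr(YB)$, where $B$ is a combination of holonomies whose coefficients are trace polynomials. For any trace polynomial $F$, integration by parts gives
\[
\EE[(\sS\Phi)F]=-\frac1N\sum_{a,b}\EE[\Phi(\eps_{ab})\,\delta_{e,ba}F]=-\frac1{N^2}\EE\Big[\sum_{a,b}B_{ba}\,\delta_{e,ba}F\Big].
\]
The last sum is a trace polynomial, hence bounded, and it vanishes unless $F$ involves $e$. So the inner product of $T_x\sS\Phi$ and $T_y\sS\Phi$ is $O(N^{-2})$, and it is zero when $|x-y|$ exceeds a constant.
\end{proof}

For $\Phi(Y)=\tr(YQ_\ell)$, where $\ell$ is based at the initial vertex of $e$, the equation $(\sS\Phi)^\infty(\tau)=0$ reads
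\begin{equation}\label{eq:MLE}
\sum_{\ell=\ell_1e\ell_2}\tau(\ell_1)\tau(e\ell_2)-\sum_{\ell=\ell_1e^{-1}\ell_2}\tau(\ell_1e^{-1})\tau(\ell_2)+\beta\sum_{p\in\cP(e)}\big(\tau(p\ell)-\tau(p^{-1}\ell)\big)=0 .
\end{equation}
This is the \textbf{limiting master loop equation}. Its three sums correspond to positive splittings, negative splittings and deformations. If $\tau$ satisfies \eqref{eq:MLE} for all $e$ and $\ell$, then $(\sS\Phi)^\infty(\tau)=0$ for all $\Phi$, by the second rule in \eqref{eq:contr}.

\subsection{Reflection positivity}\label{sec:RP}

We recall the two forms of reflection positivity \cite{OS}.

\medskip\noindent\underline{\textbf{Reflection in a layer}}. Given the matrices in the layers $t=0$ and $t=L/2$, the two halves of the torus are independent, and $\theta_0$ exchanges their conditional laws.

\medskip\noindent\underline{\textbf{Reflection between layers}}. The reflection $\theta_{1/2}$ exchanges the halves $\{1-L/2\leq t\leq0\}$ and $\{1\leq t\leq L/2\}$. By a gauge transformation, we may set all matrices on the edges joining them to the identity. Let $u$ be the configuration on the first half and $v$ the mirror image of the configuration on the second. The density of $(u,v)$ is
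\begin{equation}\label{eq:link}
\psi(u)\,\psi(v)\,k(u,v),\qquad k(u,v):=\exp\Big(\beta N\sum_f\Tr(u_fv_f^*+v_fu_f^*)\Big),
\end{equation}
where $\psi$ is smooth and positive, and $f$ runs over the positively oriented edges of the layers $t=0$ and $t=1-L/2$. The kernel $k$ is positive semidefinite since $\beta>0$. Note that $\EE[F]\geq0$ whenever $F(u,v)k(u,v)$ is a positive semidefinite kernel.

\medskip
In particular, for $c\in\frac12\ZZ$ and a trace polynomial $H$ supported in $\{c\leq t\leq c+L/2\}$,
\begin{equation}\label{eq:RP}
\EE\big[\overline{\theta_cH}\,H\big]\geq0 .
\end{equation}

\section{Main results and open problems}

Throughout this section $d\geq3$, $\beta>0$, and the gauge group is $\U(N)$ or $\SU(N)$. The notation $N,L\to\infty$ means $\min(N,L)\to\infty$, with no relation imposed between $N$ and $L$.

\subsection{Factorization at every coupling}

\begin{thm}[\textsc{wilson loops equal their spatial averages}]\label{thm:torus}
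For every loop $\ell$,
\[
\lim_{N,L\to\infty}\EE\bigg|W_\ell-\frac1{|\Lambda|}\sum_{x\in\Lambda}W_{\ell+x}\bigg|^2=0 .
\]
\end{thm}

\begin{thm}[\textsc{factorization in pure phases}]\label{thm:pure}
For each $N$, let $\mu_N$ be a periodic state and $\mu_N=\int\nu\,\pi_N(d\nu)$ its decomposition into pure phases. Then, for every loop $\ell$,
\[
\lim_{N\to\infty}\int\Var_\nu(W_\ell)\,\pi_N(d\nu)=0 .
\]
Moreover, there are sets $\mathcal G_N$ of pure phases with $\pi_N(\mathcal G_N)\to1$ such that every sequence $\nu_N\in\mathcal G_N$ factorizes. Every subsequence of such a sequence has a further subsequence along which
\[
\EE_{\nu_N}[W_{\ell_1}\cdots W_{\ell_n}]\longrightarrow\prod_{i=1}^n\phi(\ell_i)\qquad\text{for all loops }\ell_1,\dots,\ell_n ,
\]
where $\phi\in\cT$ is translation invariant and solves \eqref{eq:MLE}.
\end{thm}

In particular, if at some $\beta$ the translation invariant Gibbs measure is unique for all large $N$, then it factorizes. No mass gap or uniformity in $N$ has to be assumed.

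\subsection{Master fields}

The limits satisfy a positivity condition in addition to \eqref{eq:MLE}. For a probability measure $\rho$ on the unit circle, define an operator on Laurent polynomials by
\begin{equation}\label{eq:Erho}
(\bE_\rho f)(x):=\beta(x-x^{-1})f(x)+\int x\,\frac{f(x)-f(x')}{x-x'}\,\rho(dx').
\end{equation}

\begin{defn}\label{def:master}
We say that $\rho$ is \textbf{admissible} if it is invariant under complex conjugation and
\begin{equation}\label{eq:adm}
\int q(\bE_\rho)^2x^j\,\rho(dx)\geq0\qquad\text{for $j=0,1$ and all real polynomials }q .
\end{equation}
A \textbf{master field} is an element $\tau\in\cT$ which solves \eqref{eq:MLE} and whose plaquette measures $\rho_p$ are all admissible. We denote the set of master fields by $\cK$.
\end{defn}

The set $\cK$ is compact and invariant under lattice symmetries.

\begin{thm}[\textsc{the large-$N$ limit}]\label{thm:limits}
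Every limit point, as $N,L\to\infty$, of the law of $\tau_Q$ under $\mu_{N,L}$ is supported on translation invariant master fields. Moreover, a master field is determined by its values on the loops contained in any two adjacent layers and the edges joining them.
\end{thm}

\subsection{Open problems}

\begin{enumerate}
\item Is the limit $\phi$ unique for all but finitely many $\beta$? Does it have a surface representation at weak coupling?
\item The bound of Proposition \ref{prop:IR} has order $N^{-2}$, but the rate is lost when we approximate a general loop. Is $\Var(W_\ell)=O(N^{-2})$ in the pure phases?
\item Does Theorem \ref{thm:pure} hold for all ergodic Gibbs measures, including those not arising from periodic boundary conditions?
\end{enumerate}

The rest of the paper is organized as follows. Section \ref{sec:tools} introduces our two main tools. In Section \ref{sec:proof} we prove the three theorems for $\U(N)$, assuming the One-plaquette lemma \ref{lem:one}, which is proved in Section \ref{sec:oneplaq}. Section \ref{sec:SUN} gives the changes needed for $\SU(N)$.

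\section{Two fundamental tools: the Wick product and electric polynomials}\label{sec:tools}

\subsection{The Wick product}\label{sec:wick}

We work in the gauge \eqref{eq:link}. A trace polynomial supported in the slab is a function of the matrices $u_f,v_f$, with $f$ in the layer $t=0$. Writing inverses as adjoints, we view it as a polynomial $A(u,v)$ in real coordinates on the space of all complex matrices. Then $\theta_{1/2}A(u,v)=A(v,u)$. In these coordinates,
\[
k(u,v)=e^{\langle u,v\rangle/s},\qquad\langle u,v\rangle:=\sum_f\Re\Tr(u_fv_f^*),\qquad s:=\frac1{2\beta N}.
\]
Define $A^\sharp(u,v):=\overline{A(v,u)}$ and the \textbf{Wick product}
\[
(A\star B)(u,v):=\exp\big(s\langle\partial_{v'},\partial_{u'}\rangle\big)\,A(u,v')B(u',v)\Big|_{u'=u,\,v'=v}.
\]
The exponential series terminates, since $A$ and $B$ are polynomials.

\begin{lem}\label{lem:wick}
Let $A$ and $B$ be trace polynomials supported in the slab.
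\begin{enumerate}
\item[(a)] The kernel $(A\star A^\sharp)\,k$ is positive semidefinite.
\item[(b)] We have $A\star B=AB+N^{-2}R$, where $R$ is a trace polynomial. If there is no edge $f$ such that both $A$ and $B$ involve $u_f$ or $v_f$, then $R=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\mathbf A$ be the differential operator $A(u,s\partial_u)$, with all derivatives to the right of the coefficients. Then $\mathbf A_uk=A(u,v)k$, and the complex conjugate operator acting on $v$ gives $\overline{\mathbf A}_vk=A^\sharp k$. By the Leibniz rule, $\mathbf A_u\overline{\mathbf A}_vk=(A\star A^\sharp)k$. Expanding $k$ in monomials, this equals
\[
\sum_\alpha\frac{(\mathbf Au^\alpha)\,\overline{(\mathbf Av^\alpha)}}{\alpha!\,s^{|\alpha|}},
\]
which is positive semidefinite.

(b) One application of $s\langle\partial_{v'},\partial_{u'}\rangle$ selects a pair of letters $v'_f,u_f'^*$ or $v_f'^*,u'_f$, replaces them by $\eps_{ab},\eps_{ba}$, and sums over $a,b$ with the factor $(\beta N)^{-1}$. By \eqref{eq:contr}, it either splits a trace in two with a factor $\beta^{-1}$, or joins two traces with a factor $\beta^{-1}N^{-2}$. The resulting words are again closed paths. The first application necessarily joins a trace of $A$ to a trace of $B$.
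\end{proof}

\begin{cor}[\textsc{reflection between layers}]\label{cor:link}
If $F$ is a trace polynomial supported in the slab, then $F\approx\theta_{1/2}F$.
\end{cor}

\begin{proof}
Let $A:=F-\theta_{1/2}F$. Then $A(v,u)=-A(u,v)$, so $(A_h)^\sharp=-\overline{A_h}$. Apply part (a) of Lemma \ref{lem:wick} to $A_h$, and part (b) to each pair of translates of $A$. This gives
\[
0\leq\EE\big[A_h\star(A_h)^\sharp\big]\leq-\|A_h\|_2^2+\frac C{N^2}\sum_{|x-y|\leq C}|h(x)||h(y)| .\qedhere
\]
\end{proof}

\subsection{Electric polynomials}\label{sec:electric}

For a positively oriented edge $e$ of the layer $t=0$, let $P_e$ be the holonomy of the plaquette in $\cP(e)$ which reaches the layer $t=1$. After a change of base point, the holonomy of any loop in $\{t\leq1\}$ is a word in the letters $P_e^{\pm1}$ and the letters $Q_f$ with $f$ in $\{t\leq0\}$. We call the latter \textbf{past letters}. Accordingly, we split
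\[
\delta_{e,X}=\delta^+_{e,X}+\delta^-_{e,X},\qquad R_e=R_e^++R_e^-,\qquad R_e^+:=P_e-P_e^{-1}.
\]
Here $\delta^+_{e,X}$ acts only on the letters $P_e^{\pm1}$, through $\delta^+_{e,X}P_e=XP_e$, and $\delta^-_{e,X}$ acts only on the past letters. The matrix $R_e^-$ involves only past letters in $\{-1\leq t\leq0\}$.

For a marked trace polynomial with marks at such edges $e_1,\dots,e_n$, define
\[
\sS_j^\pm\Phi:=\Phi\big|_{Y_j=\beta R^\pm_{e_j}}+\frac1N\sum_{a,b}\delta^\pm_{e_j,ba}\,\Phi\big|_{Y_j=\eps_{ab}} .
\]
This is a marked trace polynomial in the remaining variables. For $i\neq j$, the operations $\sS_i^+$ and $\sS_j^-$ commute, because they involve disjoint sets of letters. On the last remaining mark, $\sS^+_j+\sS^-_j$ is the operation $\sS$ of \eqref{eq:S}.

\begin{defn}
Let $a\leq0$. An \textbf{electric polynomial} is a linear combination of trace polynomials of the form
\[
\sS_1^+\cdots\sS_n^+\Phi ,\qquad n\geq0,
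\]
where $\Phi(Y_1,\dots,Y_n)$ involves only past letters. We write $\cE_a$ for the space of those in which all past letters lie in $\{a\leq t\leq0\}$.
\end{defn}

In the transfer matrix picture, $\sS^+$ inserts the generator of the group action on an edge, that is, the electric field. Elements of $\cE_0$ are supported in the slab.

\begin{lem}\label{lem:electric}
\begin{enumerate}
\item[(a)] Every $F\in\cE_a$ can be written as $F=F_-+\sum_i\sS\Psi_i$, where the sum is finite and $F_-$ is a trace polynomial supported in $\{\min(a,-1)\leq t\leq0\}$.
\item[(b)] The functions $F^\infty$, $F\in\cE_0$, form a unital algebra closed under complex conjugation.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We have
\[
\sS_1^+\cdots\sS_n^+\Phi=\sS\big(\sS_2^+\cdots\sS_n^+\Phi\big)-\sS_2^+\cdots\sS_n^+\big(\sS_1^-\Phi\big),
\]
and $\sS_1^-\Phi$ involves only past letters in $\{\min(a,-1)\leq t\leq0\}$. Use induction on $n$.

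(b) The electric polynomial built from $\Phi\Phi'$ is the product of those built from $\Phi$ and $\Phi'$, up to contractions between different traces. These carry a factor $N^{-2}$. Next, let $\Phi^*(Y_1,\dots,Y_n):=\overline{\Phi(-Y_1^*,\dots,-Y_n^*)}$. Since $R_e^+$ is skew-Hermitian and $\overline{\delta^+_{e,ba}F}=-\delta^+_{e,ab}\overline F$, the map $\Phi\mapsto\Phi^*$ commutes with each $\sS_j^+$. When no marks remain, it is complex conjugation.
\end{proof}

We will need the explicit form of $F^\infty$ for a single trace. Fix $\tau\in\cT$. For a word $B$ starting at the initial vertex of $e$, define
\begin{equation}\label{eq:Ee}
\bE_eB:=\beta(P_e-P_e^{-1})B+\sum_{B=B_1P_eB_2}\tau(B_1)\,P_eB_2-\sum_{B=B_1P_e^{-1}B_2}\tau(B_1P_e^{-1})\,B_2 .
\end{equation}
If $\Phi=\tr(Y_1X_1\cdots Y_nX_n)$, where the $X_j$ are words in past letters, then \eqref{eq:contr} gives
\begin{equation}\label{eq:Einf}
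(\sS_1^+\cdots\sS_n^+\Phi)^\infty(\tau)=\tau(\bE_{e_1}X_1\cdots\bE_{e_n}X_n),
\end{equation}
where each $\bE_{e_j}$ acts on everything to its right. Let $\rho_e$ be the measure of the plaquette $P_e$ under $\tau$. Comparing \eqref{eq:Ee} with \eqref{eq:Erho} on monomials, we see that
\begin{equation}\label{eq:scalar}
\bE_ef(P_e)=(\bE_{\rho_e}f)(P_e)\qquad\text{for every Laurent polynomial }f .
\end{equation}

\section{Proof of factorization}\label{sec:proof}

We show that electric polynomials satisfy an infrared bound, that the limit points are master fields, and that electric polynomials separate master fields. The Stone--Weierstrass theorem then transfers the infrared bound to all loops.

\subsection{The infrared bound}\label{sec:IR}

Translations act unitarily on $L^2(\mu_{N,L})$. So every observable has an orthogonal decomposition
\[
F=\sum_\kappa F^{(\kappa)},\qquad F^{(\kappa)}:=\frac1{|\Lambda|}\sum_{x\in\Lambda}e^{-i\kappa\cdot x}\,T_xF,\qquad\kappa\in\tfrac{2\pi}L\ZZ^d\cap(-\pi,\pi]^d .
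\]
The term $F^{(0)}$ is the spatial average of $F$. Write $\kappa=(\kappa_t,\kappa_\perp)$, and let $\Pi_t$ be the orthogonal projection onto the modes with $\kappa\neq0$ and $|\kappa_t|=|\kappa|_\infty$.

\begin{prop}[\textsc{infrared bound}]\label{prop:IR}
For every $F\in\cE_0$, we have $\|\Pi_tF\|_2\leq C/N$.
\end{prop}

\begin{proof}
\noindent\underline{\emph{Step 1: one time step.}} By Lemmas \ref{lem:electric}(a) and \ref{lem:stein}, $F\approx F_-$ with $F_-$ supported in $\{-1\leq t\leq0\}$. Condition on the layers $t=0$ and $t=L/2$. Then $F_h$ and $(F_-)_h$ are independent, and $\theta_0F_h$ is an independent copy of $F_h$. Hence
\[
\tfrac12\|F_h-\theta_0F_h\|_2^2=\EE\big[\Var(F_h\mid\text{the two layers})\big]\leq\|F_h-(F_-)_h\|_2^2 ,
\]
and so $F\approx\theta_0F$. Since $T=\theta_{1/2}\theta_0$, Corollary \ref{cor:link} gives $TF\approx\theta_{1/2}F\approx F$.

\medskip\noindent\underline{\emph{Step 2: many time steps.}} Let $\gamma(n):=\|\theta_0F_h-T^nF_h\|_2^2$. By Step 1, $\gamma(0)$ and $\gamma(1)$ are at most $C\|h\|^2/N^2$. Let $H:=T^n(1-T)F_h$, which is supported in $\{n\leq t\leq n+2\}$. Using $\theta_{n/2}T^n=\theta_0$ and \eqref{eq:RP}, we get
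\[
\gamma(n)-2\gamma(n+1)+\gamma(n+2)=-2\,\EE\big[\overline{\theta_{n/2}H}\,H\big]\leq0\qquad\text{for }0\leq n\leq L/2 .
\]
Thus $\gamma$ is concave and nonnegative on this range, so $\gamma(n)\leq n\gamma(1)$ for $n\geq1$. It follows that
\begin{equation}\label{eq:nstep}
\|F_h-T^nF_h\|_2^2\leq Cn\|h\|^2/N^2\qquad\text{for }1\leq n\leq L/2 .
\end{equation}

\medskip\noindent\underline{\emph{Step 3: summation over scales.}} Fix a transverse momentum $q$ and take $h(x)=L^{1-d}e^{-iq\cdot x}$. Then $\|h\|^2=L^{1-d}$, and $F_h$ is the sum of the $F^{(\kappa)}$ with $\kappa_\perp=q$. So \eqref{eq:nstep} becomes
\[
\sum_{\kappa:\,\kappa_\perp=q}|1-e^{in\kappa_t}|^2\,\|F^{(\kappa)}\|_2^2\leq\frac{Cn}{N^2L^{d-1}} .
\]
Each mode in the range of $\Pi_t$ satisfies $\frac\pi{2n}<|\kappa_t|\leq\frac\pi n$ for some $n=2^j\leq L/2$. For such modes $|1-e^{in\kappa_t}|^2\geq2$, and $\kappa_\perp$ takes at most $(2L/n)^{d-1}$ values. Therefore
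\[
\|\Pi_tF\|_2^2\leq\frac C{N^2}\sum_{j\geq0}2^{j(2-d)} ,
\]
and the series converges because $d\geq3$.
\end{proof}

\subsection{The limit points are master fields}\label{sec:limits}

\begin{prop}\label{prop:support}
Every limit point $\PP$, as $N,L\to\infty$, of the law of $\tau_Q$ satisfies $\PP(\cK)=1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:stein}, each of the countably many equations \eqref{eq:MLE} holds $\PP$-almost surely. By lattice symmetry, it remains to show that the measure $\rho$ of a plaquette $P=P_e$ is almost surely admissible. In the gauge \eqref{eq:link} we have $P=u_ev_e^*$, and $\theta_{1/2}$ exchanges $P$ and $P^{-1}$. Corollary \ref{cor:link} applied to $\tr P^n$ shows that $\rho$ is almost surely invariant under conjugation. We now prove \eqref{eq:adm}.

\medskip\noindent\underline{\emph{The law of $P$.}} Let $k_1(P):=\exp(\beta N\Tr(P+P^{-1}))$. Integrating out all other variables in \eqref{eq:link}, the density of $(u_e,v_e)$ is $k_1(u_ev_e^*)\,\Xi(u_e,v_e)$, where $\Xi$ is a smooth positive semidefinite kernel. So $P$ has density $k_1\omega$, with $\omega(P):=\int\Xi(Pv,v)\,dv$. The function $\omega$ is positive definite on the group, because $\omega(gg'^{-1})=\int\Xi(gv,g'v)\,dv$. We will only integrate class functions, so we may average $\omega$ over conjugation. Then $\omega=\sum_\pi a_\pi\chi_\pi$ is a combination of irreducible characters with $a_\pi\geq0$.

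\medskip\noindent\underline{\emph{Localization.}} Let $g$ be a real polynomial in the functions $\frac12\tr\big((u_ev_e^*)^n+(v_eu_e^*)^n\big)$, $n\geq1$. Then $g^\sharp=g$. By Lemma \ref{lem:wick}, on the group,
\[
k_g:=(g\star g)\,k_1=\big(g^2+N^{-2}R\big)k_1
\]
is a positive definite class function of $P$, where $R$ is a trace polynomial in $P$.

\medskip\noindent\underline{\emph{Positivity.}} For a matrix-valued function $F$ of $P$, define $(DF)_{ac}:=N^{-1}\sum_b\delta^+_{e,ba}F_{bc}$. We claim that for $j=0,1$ and every real polynomial $q$,
\begin{equation}\label{eq:posI}
I:=\int\omega(P)\,\tr\big[q(D)^2(P^jk_g)\big]\,dP\geq0 .
\end{equation}
It is enough to take $\omega=\chi_\pi$. Let $V$ be the space of $\pi$, and consider on $\CC^N\otimes V$ the operators
\[
J:=-\frac1N\sum_{a,b}\eps_{ab}\otimes d\pi(\eps_{ba}),\qquad M_j:=\int k_g(P)\,P^j\otimes\pi(P)\,dP .
\]
Integrating by parts $n$ times gives
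\[
\int\chi_\pi\,\tr\big[D^n(P^jk_g)\big]\,dP=\frac1N\Tr(J^nM_j).
\]
The operator $J$ is Hermitian. The operator $M_j$ is positive semidefinite, since $k_g$ is positive definite and $P\mapsto P^j\otimes\pi(P)$ is a unitary representation for $j=0,1$. Hence $\Tr(q(J)^2M_j)\geq0$, which proves \eqref{eq:posI}.

\medskip\noindent\underline{\emph{Passing to the limit.}} Let $\rho$ now denote the empirical spectral measure of $P$, and let $\tilde g$ be a trace polynomial in $P$. By \eqref{eq:contr} and \eqref{eq:scalar},
\[
D\big(\tilde g\,f(P)\,k_1\big)=\tilde g\,(\bE_\rho f)(P)\,k_1+N^{-2}(\cdots)\,k_1 ,
\]
where $(\cdots)$ comes from differentiating $\tilde g$ and is a finite sum of terms of the form $\tilde g'f'(P)$. Iterating this identity, we get
\[
I=\EE\Big[g^2\int q(\bE_\rho)^2x^j\,d\rho\Big]+O(N^{-2}).
\]
So the expectation of $g^2\int q(\bE_\rho)^2x^j\,d\rho$ under $\PP$ is nonnegative. The functions $g$ are dense among the real continuous functions of a conjugation invariant measure $\rho$. Therefore \eqref{eq:adm} holds $\PP$-almost surely, simultaneously for all $q$ with rational coefficients, and hence for all $q$.
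\end{proof}

\subsection{Electric polynomials separate master fields}\label{sec:separation}

The following result is proved in Section \ref{sec:oneplaq}.

\begin{lem}[\textsc{one-plaquette lemma}]\label{lem:one}
Let $\rho$ be admissible.
\begin{enumerate}
\item[(a)] If $\rho'$ is admissible and $\int\bE_\rho^n1\,d\rho=\int\bE_{\rho'}^n1\,d\rho'$ for all $n\geq0$, then $\rho'=\rho$.
\item[(b)] If $\eta$ is a complex measure with $|\eta|\leq C\rho$ and $\int\bE_\rho^n1\,d\eta=0$ for all $n\geq0$, then $\eta=0$.
\end{enumerate}
\end{lem}

\begin{prop}\label{prop:sep}
Let $\tau,\tau'\in\cK$. If $F^\infty(\tau)=F^\infty(\tau')$ for all $F\in\cE_0$, then $\tau=\tau'$.
\end{prop}

\begin{proof}
\noindent\underline{\emph{Step 1: adding a layer.}} Let $a\leq0$. We claim that if $\tau$ and $\tau'$ give the same value to $F^\infty$ for all $F\in\cE_a$, then they agree on all loops in $\{a\leq t\leq1\}$.

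By \eqref{eq:Einf} and \eqref{eq:scalar}, the numbers $\int\bE_{\rho_e}^n1\,d\rho_e$ are the same for $\tau$ and $\tau'$. By Lemma \ref{lem:one}(a), each $\rho_e$ is the same for both. Set $f_{e,k}:=\bE_{\rho_e}^k1$.

Say that a word has \textbf{rank} $n$ if it is of the form
\[
f_1(P_{e_1})X_1\cdots f_n(P_{e_n})X_n ,
\]
where the $f_i$ are Laurent polynomials and the $X_i$ are words in past letters from $\{a\leq t\leq0\}$. We call the $f_i(P_{e_i})$ its blocks. We show by induction on $n$ that $\tau$ and $\tau'$ agree on closed words of rank $n$. Words of rank $0$ give elements of $\cE_a$, so the case $n=0$ holds by assumption.

Let $n\geq1$, and consider the action \eqref{eq:Ee} of $\bE_e$ on a word of rank $n'\leq n$ whose first block is $f(P_e)$. The multiplication term, together with the terms which cut the word inside the first block, replaces $f$ by $\bE_{\rho_e}f$. A term which cuts inside the $j$-th block, with $2\leq j\leq n'$, is the trace of a word of rank $j-1$, by cyclicity, times a word of rank $n'-j+1$. Both ranks are less than $n'$. Applying this from right to left, we obtain
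\[
\tau\big(\bE_{e_1}^{k_1}X_1\cdots\bE_{e_n}^{k_n}X_n\big)=\tau\big(f_{e_1,k_1}(P_{e_1})X_1\cdots f_{e_n,k_n}(P_{e_n})X_n\big)+\mathcal R ,
\]
where $\mathcal R$ is a polynomial in the moments of the $\rho_e$ and the traces of words of rank less than $n$. The left-hand side is the same for $\tau$ and $\tau'$ by \eqref{eq:Einf}. So is $\mathcal R$, by the induction hypothesis. Hence $\tau-\tau'$ vanishes on words of rank $n$ whose blocks are all of the form $f_{e,k}(P_e)$.

Fix all blocks of such a word but one. By cyclicity and \eqref{eq:dom}, the value of $\tau-\tau'$, as a function of the remaining block $f(P_e)$, equals $\int f\,d\eta$ for a complex measure with $|\eta|\leq C\rho_e$. If this vanishes for all $f=f_{e,k}$, then it vanishes for all $f$, by Lemma \ref{lem:one}(b). In this way we replace the $n$ blocks, one at a time, by arbitrary ones. This completes the induction and proves the claim.

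\medskip\noindent\underline{\emph{Step 2: propagation.}} By Step 1 with $a=0$, the fields $\tau$ and $\tau'$ agree on the slab. Suppose that they agree on the loops in $\{a\leq t\leq b\}$, with $a<b$. After a translation we may assume that $b=0$. For $F\in\cE_a$, Lemma \ref{lem:electric}(a) and \eqref{eq:MLE} give $F^\infty=F_-^\infty$ on $\cK$, with $F_-$ supported in $\{a\leq t\leq0\}$. So Step 1 applies, and $\tau,\tau'$ agree on $\{a\leq t\leq b+1\}$. By reflection, they also agree on $\{a-1\leq t\leq b\}$. Iterating, we get $\tau=\tau'$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Fix $\ell$, a coordinate $t$ and $\epsilon>0$. By Lemma \ref{lem:electric}(b), Proposition \ref{prop:sep} and the Stone--Weierstrass theorem, there is $F\in\cE_0$ such that $|\tau(\ell)-F^\infty(\tau)|\leq\epsilon$ for all $\tau\in\cK$. By Proposition \ref{prop:support} and the compactness of $\cT$,
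\[
\limsup_{N,L\to\infty}\|W_\ell-F\|_2\leq\epsilon .
\]
Together with Proposition \ref{prop:IR}, this gives $\limsup\|\Pi_tW_\ell\|_2\leq\epsilon$. As $\epsilon$ is arbitrary, $\|\Pi_tW_\ell\|_2\to0$. Every $\kappa\neq0$ belongs to the range of $\Pi_t$ for at least one choice of the coordinate $t$. Summing over the $d$ choices yields $\|W_\ell-W_\ell^{(0)}\|_2\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limits}]
Theorem \ref{thm:torus} gives $\|W_\ell-W_{\ell+x}\|_2\to0$ for all $x$. With Proposition \ref{prop:support}, this proves the first statement. The second is Step 2 in the proof of Proposition \ref{prop:sep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}]
Let $A_R$ be the average over the translations in a box of side $R$. It is a contraction which fixes $W_\ell^{(0)}$, so
\[
\|W_\ell-A_RW_\ell\|_2\leq2\|W_\ell-W_\ell^{(0)}\|_2 .
\]
Let $L\to\infty$ along the sequence defining $\mu_N$, and then let $R\to\infty$. The mean ergodic theorem gives
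\[
\int\Var_\nu(W_\ell)\,\pi_N(d\nu)\leq4\limsup_{L\to\infty}\|W_\ell-W_\ell^{(0)}\|_2^2 .
\]
The right-hand side tends to zero as $N\to\infty$, by Theorem \ref{thm:torus}.

Now enumerate the loops as $\ell^{1},\ell^{2},\dots$, fix a metric on $\cT$, and set
\[
\mathcal V(\nu):=\sum_j2^{-j}\Var_\nu(W_{\ell^j})+\EE_\nu[\dist(\tau_Q,\cK)] .
\]
By the first part and Proposition \ref{prop:support}, $a_N:=\int\mathcal V\,d\pi_N\to0$. Take $\mathcal G_N:=\{\mathcal V\leq\sqrt{a_N}\}$, so that $\pi_N(\mathcal G_N)\to1$. Any sequence $\nu_N\in\mathcal G_N$ factorizes. Along a subsequence on which all the $\EE_{\nu_N}[W_\ell]$ converge, $\tau_Q$ converges in probability to a deterministic limit $\phi\in\cK$. This limit is translation invariant because each $\nu_N$ is.
\end{proof}

\section{Proof of the One-plaquette lemma}\label{sec:oneplaq}

Fix an admissible $\rho$. We will use the extended maximum principle \cite[Section 3.6]{Ran}: a subharmonic function which is bounded above, and whose upper limit is at most $0$ at all but finitely many boundary points, is nonpositive. This holds on any domain of the Riemann sphere whose boundary contains a segment.

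\subsection{The spectral curve}

Let $\bH:=\bE_\rho-\frac12$. Since the moments of $\rho$ are bounded by $1$, formula \eqref{eq:Ee} shows that $\bH$ is a bounded operator on the space of Laurent series with norm $\sum_n|f_n|2^{|n|}$. By \eqref{eq:adm} and Hamburger's theorem, there are positive measures $\lambda_0,\lambda_1$ on $\RR$ with
\[
\int\bH^nx^j\,d\rho=\int h^n\,\lambda_j(dh)\qquad\text{for }n\geq0,\ j=0,1 .
\]
They are compactly supported because $\bH$ is bounded, and $\lambda_0$ has mass one. Define
\[
m(w):=1-\int\frac{\lambda_0(dh)}{w-h},\qquad b(w):=\frac{w-\frac12}\beta-\int\frac{\lambda_1(dh)}{w-h} .
\]
Both functions are holomorphic in the upper half-plane and have positive imaginary part there. The function $m$ depends only on the numbers $\int\bE_\rho^n1\,d\rho$.

For $z\neq0$ off the unit circle, set
\[
\Gamma(z):=\beta(z-z^{-1})+\frac12\int\frac{z+x}{z-x}\,\rho(dx),\qquad\varphi_z(x):=\frac x{z-x} .
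\]
We have $\Gamma(\bar z)=\overline{\Gamma(z)}$ and $\Gamma(1/\bar z)=-\overline{\Gamma(z)}$. For $|z|<1$ and $|x|=1$, the Poisson kernel is
\begin{equation}\label{eq:poisson}
\mathsf p_z(x):=\frac{1-|z|^2}{|x-z|^2}=\varphi_{1/\bar z}(x)-\varphi_z(x),\qquad\text{and}\qquad\int\mathsf p_z\,d\rho=2\beta\Re(z-z^{-1})-2\Re\Gamma(z).
\end{equation}

Direct computation gives
\[
(x-x^{-1})\varphi_z=(z-z^{-1})\varphi_z-x-z^{-1},\qquad x\,\frac{\varphi_z(x)-\varphi_z(x')}{x-x'}=\varphi_z(x)\,\frac z{z-x'} .
\]
Hence $(\Gamma(z)-\bH)\varphi_z=\beta(x+z^{-1})$ for $z$ near $0$ or $\infty$. For large $|w|$, the equation $\Gamma(z)=w$ has a holomorphic solution $z_-(w)\sim-\beta/w$ near $0$ and a holomorphic solution $z_+(w)\sim w/\beta$ near $\infty$. Therefore
\begin{equation}\label{eq:resolvent}
\varphi_{z_\pm(w)}=\beta\,(w-\bH)^{-1}\big(x+z_\pm(w)^{-1}\big).
\end{equation}
Integrate this against $\rho$, using $\int\varphi_z\,d\rho=\Gamma(z)-\beta(z-z^{-1})-\frac12$. We find that both numbers $\xi=-1/z_\pm(w)$ solve
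\begin{equation}\label{eq:curve}
m(w)\,\xi-\xi^{-1}=b(w).
\end{equation}
We call \eqref{eq:curve} the \textbf{spectral curve}.

Next we extend $z_-$ to the half-plane $\Re w>0$. By \eqref{eq:poisson}, $\Re\Gamma(z)\leq\beta(|z|^{-1}-|z|)$ in the unit disc. So on circles of radius close to $1$, the function $\Gamma-w$ has negative real part and winding number zero. It has one simple pole in the disc, hence exactly one zero $z_-(w)$, which depends holomorphically on $w$. Define
\[
r(w):=-1/z_-(w),\qquad\Re w>0 .
\]
Then
\begin{equation}\label{eq:rbound}
1<|r(w)|\leq C(1+|w|),
\end{equation}
where the upper bound comes from the pole of $\Gamma$ at $0$. Moreover $r(\bar w)=\overline{r(w)}$ and $r(w)\sim w/\beta$, so $r$ is positive on $(0,\infty)$. We let $\log r$ be the branch which is real there.

By analytic continuation, $r$ solves \eqref{eq:curve} throughout the quadrant $\mathcal D:=\{\Re w>0,\ \Im w>0\}$. It takes no negative value in $\mathcal D$, since this would give $\Im b=r\Im m<0$. Thus $|\arg r|<\pi$ in $\mathcal D$.

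\subsection{Boundary values on the imaginary axis}

\begin{lem}\label{lem:onecut}
The function $r$ extends continuously to the points $iy$, $y\neq0$, and there is $y_0\geq0$ with the following properties.
\begin{enumerate}
\item[(a)] For $0<|y|\leq y_0$, we have $|r(iy)|=1$.
\item[(b)] For $|y|>y_0$, we have $|r(iy)|>1$, and $r$ extends holomorphically across the axis at $iy$.
\item[(c)] For $y>y_0$, we have $\arg r(iy)=\frac\pi2-\frac12\arg m(iy)$, where $\arg m\in(0,\pi)$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry it is enough to consider $y>0$. For large $y$ we have $z_+(iy)=1/\overline{z_-(iy)}$, so the two roots of \eqref{eq:curve} at $w=iy$ are $r$ and $1/\bar r$. Their product is $-1/m$. Hence $m=-\bar r/r$ and $b=-\bar r-1/r$, which gives
\[
|m(iy)|=1,\qquad-\frac{b(iy)^2}{m(iy)}=\big(|r|+|r|^{-1}\big)^2 .
\]
Define $\sigma:=-ib/\sqrt m$ in the upper half-plane, with the principal square root. We have shown that $|m(iy)|=1$ and $\sigma(iy)\in\RR$ for large $y$. By analyticity, both hold for all $y>0$. Since $\sigma\neq0$ and $\arg b-\frac12\arg m-\frac\pi2\in(-\pi,\frac\pi2)$, we have $\sigma(iy)>0$.

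In $\mathcal D$, set
\[
\Omega:=\log r+\tfrac12\log m-\tfrac{i\pi}2,\qquad\zeta:=e^\Omega=-i\sqrt m\,r .
\]
Then $-\frac{3\pi}2<\Im\Omega<\pi$, and \eqref{eq:curve} becomes $\zeta+\zeta^{-1}=\sigma$. The cluster set of $\zeta$ at $iy$ is connected and consists of roots of this quadratic equation, so it is a single point. Hence $\zeta$, $\Omega$ and $r$ extend continuously to the positive imaginary axis, where $\Re\Omega=\log|r|\geq0$.

If $\sigma(iy)>2$, then $\zeta(iy)>1$ is a simple root, so $\zeta$ and $r$ extend holomorphically across the axis at $iy$. If $\sigma(iy)\leq2$, then $|\zeta(iy)|=1$. In both cases $\Re\zeta(iy)>0$, and the range of $\Im\Omega$ forces $|\Im\Omega(iy)|<\frac\pi2$. In summary, on the positive imaginary axis,
\[
\Im\Omega=0\ \text{ where }\sigma\geq2,\qquad\Re\Omega=0\ \text{ where }\sigma\leq2 .
\]

We claim that $\Im\Omega\leq0$ in $\mathcal D$. Extend $\Im\Omega$ to the upper half-plane as an even function of $\Re w$. The extension is bounded and continuous. By Schwarz reflection it is harmonic near the points $iy$ with $\sigma(iy)<2$, and it vanishes at the other points of the axis. So its positive part is subharmonic. At the nonzero real points its upper limit is at most $0$, since $\arg r\to0$ there and $\arg m<\pi$. The claim follows from the extended maximum principle.

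At a point $iy$ with $\sigma(iy)>2$, the function $\Im\Omega$ vanishes and is nonpositive to the right. The Cauchy--Riemann equations then give $\partial_y\Re\Omega(iy)\geq0$. So the continuous function $\log|r(iy)|$ is nondecreasing on every component of the open set
\[
\{y>0:\sigma(iy)>2\}=\{y>0:|r(iy)|>1\}.
\]
Such a component cannot have a finite upper endpoint. Hence this set, which contains all large $y$, is an interval $(y_0,\infty)$. On it $\Im\Omega=0$, which is (c).
\end{proof}

\subsection{Proofs of the two statements}

\begin{proof}[Proof of Lemma \ref{lem:one}(a)]
Let $r'$ and $y_0'$ be the objects associated with $\rho'$. The hypothesis says that $\rho$ and $\rho'$ have the same function $m$. By symmetry we may assume that $y_0\leq y_0'$. Consider
\[
\Delta:=\log r-\log r'\qquad\text{on }\{\Re w>0\}.
\]
By Lemma \ref{lem:onecut}(c), $\Delta(iy)$ is real for $|y|>y_0'$. So the formula $\Delta(-\bar w)=\overline{\Delta(w)}$ extends $\Delta$ holomorphically to $\CC\setminus[-iy_0',iy_0']$. Both $r$ and $r'$ have the form $w/\beta+O(1)$ near infinity, so $\Delta$ is holomorphic at $\infty$ with $\Delta(\infty)=0$. By \eqref{eq:rbound}, $\Re\Delta$ is bounded.

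If $y_0'=0$, then the singularity at $0$ is removable and $\Delta=0$. If $y_0'>0$, then at each point $iy\neq0$ of the slit, $\Re\Delta$ tends from both sides to $\log|r(iy)|\geq0$. So $\Re\Delta\geq0$ by the extended maximum principle. Since $\Re\Delta$ vanishes at the interior point $\infty$, again $\Delta=0$.

Thus $\rho$ and $\rho'$ have the same function $z_-$. Their functions $\Gamma$ then agree on an open subset of the disc, and so $\rho=\rho'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:one}(b)]
Consider the harmonic function
\[
\mathsf h(w):=\int\mathsf p_{z_-(w)}\,d\eta\qquad\text{on }\{\Re w>0\}.
\]
Using $|\eta|\leq C\rho$, formula \eqref{eq:poisson}, and the bound $\mathsf p_z\leq(1+|z|)/(1-|z|)$, we get
\[
|\mathsf h|\leq C\min\Big\{2\beta\big(|r|-|r|^{-1}\big),\ \frac{|r|+1}{|r|-1}\Big\}.
\]
So $\mathsf h$ is bounded. By Lemma \ref{lem:onecut}(a), it tends to $0$ at $iy$ for $0<|y|\leq y_0$.

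For $|y|>y_0$, Lemma \ref{lem:onecut}(b) shows that $\mathsf h$ has a boundary value $\mathsf h(iy)$ which is real analytic in $y$. By \eqref{eq:resolvent}, for large $|w|$,
\[
\varphi_{z_+(w)}-\varphi_{z_-(w)}=\beta\big(z_+(w)^{-1}-z_-(w)^{-1}\big)\sum_{n\geq0}w^{-n-1}\,\bH^n1 .
\]
By hypothesis, the right-hand side integrates to zero against $\eta$. For $w=iy$, the left-hand side is $\mathsf p_{z_-(iy)}$, by \eqref{eq:poisson}. Hence $\mathsf h(iy)=0$ for large $|y|$, and therefore for all $|y|>y_0$.

The bounded harmonic function $\mathsf h$ has zero boundary values except possibly at $0$ and $\infty$, so it vanishes. The Poisson integral of $\eta$ thus vanishes on an open subset of the disc, and hence on the whole disc. This gives $\eta=0$.
\end{proof}

\section{The group $\SU(N)$}\label{sec:SUN}

Reflection positivity and the results of Section \ref{sec:wick} hold for $\SU(N)$ without change. In particular, Corollary \ref{cor:link} shows that in every limit the plaquette measures are invariant under conjugation, so that
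\begin{equation}\label{eq:imag}
\tau(p)-\tau(p^{-1})=0\qquad\text{for every plaquette }p .
\end{equation}

In all derivatives, replace the matrix $X$ by its traceless part $X-\tr X$. This has two effects. First, $R_e$ and $R_e^\pm$ are replaced by their traceless parts. Second, every contraction of a derivative with a letter acquires an additional term, which is $N^{-2}$ times a (marked) trace polynomial. Lemmas \ref{lem:stein} and \ref{lem:electric} and Proposition \ref{prop:IR} keep their proofs. The operator $J$ in the proof of Proposition \ref{prop:support} is now built from $d\pi(\eps_{ba}-\tr\eps_{ba})$, and it is still Hermitian.

The limiting expressions in \eqref{eq:MLE}, \eqref{eq:adm} and \eqref{eq:Einf} change only by multiples of the left-hand sides of \eqref{eq:imag}. These vanish in every limit and on $\cK$. Hence the limit points are supported on the same set $\cK$, and the functions $F^\infty$, $F\in\cE_a$, have the same restrictions to $\cK$ as for $\U(N)$. Proposition \ref{prop:sep} and the proofs of the three theorems then apply as written.

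\end{document}
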